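\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib,algorithm}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}\newcommand{\bbR}{\mathbb R}\newcommand{\bbE}{\mathbb E}
\newcommand{\dist}{{\rm dist}}\newcommand{\tr}{{\rm tr}}\newcommand{\tF}{{\rm F}}
\newcommand{\op}{{\rm op}}\newcommand{\Zoom}{{\rm Zoom}}
\newtheorem{Theorem}{Theorem}\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}\newtheorem{Corollary}{Corollary}
\newtheorem{Assumption}{Assumption}\newtheorem{Definition}{Definition}
\newtheorem{Remark}{Remark}

\title{Functional Tensor Singular Value Decomposition\\ with Arbitrary Rank and Arbitrary Remainder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
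\maketitle

\begin{abstract}
This paper shows that the rank-one terms which approximately split off from an order-3 tensor can be found in polynomial time, whatever the rank and size of the rest of the tensor. The method combines a regularized operator scaling with a random walk on the functional mode, and needs no starting point. For the CP model with two well-conditioned factor matrices, we obtain counterparts of the two basic theorems on the matrix SVD. First, each component is recovered under adversarial noise with error of order noise over gap. The bound is optimal for bounded condition number, and it does not involve the rank, the dimensions or the ratios of the singular values. Earlier guarantees for this model required inverse-polynomially small noise or nearly orthogonal factors. Second, for every data tensor and with no gap condition, $(1+\gamma)r$ terms suffice to come within a constant factor of the best such model of rank $r$. The known polynomial-time algorithms use on the order of $r^2$ terms.
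\end{abstract}

\section{Introduction}\label{sec:intro}

Three facts make the matrix singular value decomposition (SVD) dependable. It can be computed for every matrix. Each singular vector moves by at most the size of the noise divided by a gap \citep{wedin}. Its truncations are the best low-rank approximations. None of these facts deteriorates with the rank or the dimension.

The corresponding model for a tensor with two tabular modes and one functional mode is the canonical polyadic (CP) decomposition
\begin{equation}\label{eq:cp}
\cY=\cX+\cE,\qquad \cX=\sum_{l=1}^r\lambda_l\,a_l\circ b_l\circ\xi_l,
\end{equation}
with unit vectors $a_l\in\bbR^{p_1}$, $b_l\in\bbR^{p_2}$ and unit functions $\xi_l$. \citet{hsz} introduced it under the name functional tensor SVD. They proved local convergence of a power iteration when all factors are orthogonal up to $O(r^{-2})$ and the remainder is at most $O(1/r)$ times the weakest component. They left the initialization for $r>1$ open. The applications that motivate the model call for much weaker conditions.
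\begin{itemize}
\item \emph{Longitudinal studies.} In the microbiome analysis of \citet{hsz}, the three reported components explain 31\% of the variation. The part left unexplained is neither small nor known to have low rank.
\item \emph{Dynamic networks.} A large network may have many overlapping latent factors with similar time courses. Smooth time courses cannot all be nearly orthogonal, since a ball of smooth functions is compact in $L^2$ and contains only boundedly many nearly orthogonal unit elements.
\end{itemize}

We therefore ask how much of the matrix theory survives for nonorthogonal CP models of any rank, and for components that sit inside a tensor with no CP structure at all.

\subsection{Contributions}

Our first result concerns \emph{every} tensor. We call $\xi$ a singular function if, up to a small residual, one contrast of the subjects and one contrast of the features both follow the time course $\xi$ and interact with each other. Theorem \ref{thm:list} computes, in polynomial time, a list that approximates every singular function. Theorem \ref{thm:component} then recovers the whole rank-one term, provided that the remainder does not contain the same time course. The remainder may have any rank and may be arbitrarily larger than the term being recovered.

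Our second result is an algorithmic Wedin theorem for \eqref{eq:cp}. Suppose the matrices $[a_1,\dots,a_r]$ and $[b_1,\dots,b_r]$ have bounded condition number, $\xi_l$ is at angle at least $\delta_0$ from the other functions, and the two tabular matricizations of $\cE$ have spectral norm at most $E$. Once $\lambda_l\delta_0\gtrsim E$, Theorem \ref{thm:wedin} gives
$$\dist(\hat a_l,a_l)\vee\dist(\hat b_l,b_l)\lesssim \frac{E}{\lambda_l\delta_0},\qquad \dist(\hat\xi_l,\xi_l)\lesssim\frac E{\lambda_l},$$
for every $r\le p_1\wedge p_2$. Both rates are optimal (Proposition \ref{prop:lower}).

Our third result is an approximate Eckart--Young theorem. It places no condition on the data or on the functions $\xi_l$. Theorem \ref{thm:ey} solves the least squares problem over well-conditioned models of rank $r$ within a constant factor, using $\lceil(1+\gamma)r\rceil$ terms for any fixed $\gamma>0$.

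\subsection{Related Work}

Linear independence in two modes and pairwise non-parallel factors in the third are the classical conditions for \emph{Jennrich's algorithm} \citep{harshman,lra}. Its robust analyses tolerate noise that is inverse polynomial in the rank or dimension \citep{gvx,bcmv}. The error bounds for randomized simultaneous diagonalization also grow with the dimension \citep{hk}. \citet{sivan} recently gave a polynomial-time algorithm for exact decomposition under Kruskal's condition. Our concern is instead noise of constant relative size.

Rank-free bounds are known for \emph{orthogonally decomposable tensors}. \citet{ay} proved sharp perturbation bounds for them. The closest algorithmic result is Theorem 1.1 of \citet{mss}, which recovers orthonormal components under constant noise in a matricization norm; see also \citet{ss} and \citet{agmr}. These methods reach nonorthogonal models by whitening with a separately observed second moment, which \eqref{eq:cp} does not provide. From \citet{mss} we take the idea that a Gaussian contraction favors a given component with inverse-polynomial probability. The idea of changing coordinates so that components become singular tuples of value one appears in \citet{wpks}.

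For \emph{low-rank approximation} of an arbitrary tensor, \citet{bcv} and \citet{swz} output rank $r$ in time exponential in $r^2$. In polynomial time, \citet{swz} obtain relative error $1+\epsilon$ with rank $O(r^2/\epsilon^2)$. Their competitor is unrestricted and their error factor is better than ours. They also show that rank $c_0r$ is unattainable for some $c_0>1$ under the exponential time hypothesis, so Theorem \ref{thm:ey} needs some restriction on the competitor.

Our proofs use three known tools. The scaling step is a regularized form of operator scaling \citep{gurvits}, and its fixed-point equation is the one studied by \citet{hrs}. The random walk is a density-matrix version of stochastic localization \citep{eldan}, analyzed with the potential of matrix multiplicative weights \citep{ak}. The last step of Theorem \ref{thm:ey} is the subset selection of \citet{gs}. The main new observation is that the regularized scaling turns every approximate rank-one direct summand into a near-maximizer of the tensor. This uses nothing about the other terms, so the functional mode can be magnified and the argument repeated.

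\section{Singular Components of a Functional Tensor}\label{sec:model}

\subsection{Notation and Preliminaries}

Let $\cY\in\bbR^{p_1}\otimes\bbR^{p_2}\otimes\cH$ for a real Hilbert space $\cH$, and put $p=p_1+p_2$. The curves $\cY_{ij\cdot}$ span a space of dimension at most $p_1p_2$. We thus identify $\cH$ with $\bbR^m$ and write $Y_1,\dots,Y_m\in\bbR^{p_1\times p_2}$ for the slices. If a target function lies outside that span, we append zero slices in the analysis; this changes no output of our algorithms.

Write $Y(h)=\sum_kh_kY_k$, and likewise for other tensors and tuples of matrices. The matrix $\cY\times_1u$ has columns $Y_k^\top u$, and $\cY\times_2v$ has columns $Y_kv$. For a linear map $L$ on $\cH$, the tensor $\cY\times_3L$ is obtained by applying $L$ to every curve. For a unit function $\zeta$, we set
$$\cY^{\zeta}=\cY\times_3(I-\zeta\zeta^\top),$$
which removes the time course $\zeta$ from every curve.

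The norm $\|\cdot\|$ is Euclidean for vectors and spectral for matrices. With $\cM_j$ the mode-$j$ matricization, let $\|\cE\|_\op=\|\cM_1(\cE)\|\vee\|\cM_2(\cE)\|$. For $\cH=L^2[0,1]$ this is at most $\sup_t\|\cE_{\cdot\cdot t}\|$, the measure of the remainder used by \citet{hsz}. The sine of the angle between two vectors is denoted by $\dist$. It is a metric on lines, and $\dist(\zeta,\xi)=\|\zeta\zeta^\top-\xi\xi^\top\|$ for unit vectors. The letters $C,C_0$ denote absolute constants.

Running times refer to exact real arithmetic. Gaussian sampling and symmetric eigendecomposition count as polynomial-time operations. So does semidefinite programming, which only Algorithm \ref{alg:ey} uses.

\subsection{Singular Triples}

\begin{Definition}\label{def:triple}
Unit vectors $(x,y,\xi)$ form a \emph{singular triple} of $\cY$, with value $\mu>0$ and residual at most $\varepsilon$, if
$$x^\top Y(\xi)y=\mu,\qquad \|\cY^\xi\times_1x\|_\tF\le\varepsilon,\qquad\|\cY^\xi\times_2y\|_\tF\le\varepsilon .$$
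We then call $\xi$ a \emph{singular function}.
\end{Definition}

If $\varepsilon=0$, the tensor $\cY-\mu^{-1}(Y(\xi)y)\circ(Y(\xi)^\top x)\circ\xi$ is annihilated by $x$ in mode 1 and by $y$ in mode 2. A triple with zero residual therefore describes a rank-one direct summand, which need not be orthogonal to the rest. In \eqref{eq:cp}, the vectors $x$ and $y$ come from the bases dual to $\{a_l\}$ and $\{b_l\}$.

It matters that the definition is two-sided. The condition on $x$ alone asks for a nearly rank-one matrix in a given subspace. That is the best separable state problem, which has no polynomial-time algorithm under the exponential time hypothesis \citep{hm,bks}.

\subsection{Model Identifiability}

The following limits apply to every estimator, whatever its running time.

\begin{Proposition}\label{prop:lower}
Let $0<\delta_0\le1$ and $0<E\le\lambda\delta_0$. There are two rank-two tensors $\cX,\cX'$ as in \eqref{eq:cp}, with orthonormal tabular factors, singular values $\lambda$ and the same functions $\xi_1,\xi_2$ at distance $\delta_0$, such that
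$$\|\cX-\cX'\|_\op\le E,\qquad \dist(a_1,a_1')=\dist(b_1,b_1')=\frac{E}{2\lambda\delta_0}.$$
There are also two rank-one tensors with singular value $\lambda$, within $E$ of each other, whose functions are at distance at least $E/(2\lambda)$.
\end{Proposition}

\section{Methods for Functional Tensor SVD}\label{sec:method}

\noindent{\bf Magnification, scaling and localization.} All our procedures are built from Algorithm \ref{alg:zoom}. It takes a guess $\zeta$ within distance $\eta$ of a singular function and returns a list that contains a better guess. When $\eta=1$, every $\zeta$ qualifies, so no prior information is needed. The parameter $\beta\in(0,1/3]$ is the failure probability of one call.

\begin{algorithm}[ht]
\caption{$\Zoom(\zeta,\eta,\varepsilon,\alpha)$}\label{alg:zoom}
\begin{enumerate}
\item (Magnify.) Put $L=\zeta\zeta^\top+\eta^{-1}(I-\zeta\zeta^\top)$, $\cY'=\cY\times_3L$ and $\tau=\varepsilon/\eta$.
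\item (Scale.) Starting from $P_0=\tau I$, iterate
$$Q_t=\tau I+\sum_kY_k'^\top P_t^{-1}Y_k',\qquad P_{t+1}=\tau I+\sum_kY_k'Q_t^{-1}Y_k'^\top$$
until $P_{t+1}\preceq(1+\alpha)P_t$. With $P=P_{t+1}$ and $Q=Q_t$, put
$$K_k=P^{-1/2}Y_k'Q^{-1/2},\qquad M_k=\begin{pmatrix}0&K_k\\K_k^\top&0\end{pmatrix}.$$
\item (Localize.) Let $c(z)\in\bbR^m$ have entries $\tr(M_ke^{M(z)})/\tr\,e^{M(z)}$, and let $N=\lceil\log p/(8\alpha^2)\rceil$. Run $\lceil30p^4\log(1/\beta)\rceil$ independent copies of the walk
$$z_0=0,\qquad z_{t+1}=z_t+\alpha\,c(z_t)+\sqrt\alpha\,g_t,\qquad 0\le t<N,$$
where the $g_t$ are independent standard Gaussian vectors.
\item Return all nonzero vectors $L^{-1}c(z_t)$, $0\le t<N$, normalized to unit length.
\end{enumerate}
\end{algorithm}

\medskip\noindent{\bf Recovery of components.} We compare guesses through the score $S=S_1\wedge S_2$, where
\begin{equation}\label{eq:score}
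S_1(\zeta)=\max_{u\ne0}\frac{\|Y(\zeta)^\top u\|}{(\|\cY^\zeta\times_1u\|_\tF^2+\varepsilon^2\|u\|^2)^{1/2}},\qquad
S_2(\zeta)=\max_{v\ne0}\frac{\|Y(\zeta)v\|}{(\|\cY^\zeta\times_2v\|_\tF^2+\varepsilon^2\|v\|^2)^{1/2}}.
\end{equation}
Each maximum is a symmetric generalized eigenvalue problem. Algorithm \ref{alg:recover} uses the score to turn a list of rough guesses into rank-one terms. Its parameters $\kappa\ge1$ and $\delta\in(0,1]$ are those of Assumption \ref{as:component} below, and we put $\alpha_*=2^{-22}\kappa^{-2}$.

\begin{algorithm}[ht]
\caption{Recovery of components from a list $\cL$}\label{alg:recover}
\begin{enumerate}
\item For each $\zeta\in\cL$ and $j=0,\dots,\lceil\log_2(2+\|\cY\|_\tF/\varepsilon)\rceil$, put $\eta_j=2^{-j}\delta/32$ and call $\Zoom(\zeta,\eta_j,\varepsilon,\alpha_*)$. Replace $\zeta$ by a vector of highest score among $\zeta$ and the outputs within distance $2\eta_j$ of $\zeta$.
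\item Discard the vectors with score below $64\kappa/\delta$. Go through the others in decreasing order of score, and keep a vector if it is at distance more than $\delta/8$ from all those already kept.
\item For each kept $\zeta$, take maximizers $u,v$ in \eqref{eq:score}, scaled so that $\hat b=Y(\zeta)^\top u$ and $\hat a=Y(\zeta)v$ are unit vectors. If $u^\top Y(\zeta)v\ne0$, return $\hat\lambda\,\hat a\circ\hat b\circ\hat\xi$ with $\hat\xi=\zeta$ and $\hat\lambda=1/(u^\top Y(\zeta)v)$.
\end{enumerate}
\end{algorithm}

\medskip\noindent{\bf Initialization.} We build the input list in one of two ways. In both, $\cL_0$ consists of one arbitrary unit vector.
\begin{itemize}
\item[(A)] \emph{Arbitrary tensors.} Given $\rho\in(0,2^{-11}]$ and an integer $k\ge1$, put $\eta_j=(2^{11}\rho)^{1-2^{-j}}$. For $j<k$, let $\cL_{j+1}=\bigcup_{\zeta\in\cL_j}\Zoom(\zeta,\eta_j,\varepsilon,2\rho/\eta_j)$. Return $\cL_k$.
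\item[(B)] \emph{CP models.} Put $\eta_j=2^{-j}$. While $\eta_j>\delta/32$, collect the elements of $\bigcup_{\zeta\in\cL_j}\Zoom(\zeta,\eta_j,\varepsilon,\alpha_*)$ with score at least $16\kappa/\eta_j$. Let $\cL_{j+1}$ be a maximal subset of them with pairwise distances above $\eta_j/4$. Return the last list.
\end{itemize}

\noindent{\bf Low-rank approximation.} When the functions are not separated, individual components are not identifiable. We then choose among the guesses by a semidefinite program, with one $p_1\times p_1$ matrix $W_\zeta$ for each $\zeta\in\cL$:
\begin{equation}\label{eq:sdp}
D(\cL)^2=\min\Big\{\sum_{\zeta\in\cL}\tr\big(W_\zeta\,\cM_1(\cY^\zeta)\cM_1(\cY^\zeta)^\top\big):\ W_\zeta\succeq0,\ \ I\preceq\sum_{\zeta\in\cL}W_\zeta\preceq\kappa^2I\Big\}.
\end{equation}
By Carath\'eodory's theorem, we can reweight an optimal solution, keeping its sum and its cost, so that at most $p_1^2+1$ of the $W_\zeta$ are nonzero. We always do so.

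\begin{algorithm}[ht]
\caption{Approximation of rank $r'\ge r$ with tolerance $\omega>0$}\label{alg:ey}
Put $\alpha=2^{-14}\kappa^{-4}$, $K=8\kappa^2/\alpha$ and $\omega_0=\omega/\sqrt r$. Let $\cL$ consist of one unit vector.
\begin{enumerate}
\item Repeat the following $\lceil\log_2(2+\|\cY\|_\tF/\omega)\rceil$ times. Form $\cL^+$ by adding to $\cL$ the outputs of $\Zoom(\zeta,\eta,\varepsilon,\alpha)$, for all $\zeta\in\cL$ and all powers of two $\eta\in[\omega_0/(2\kappa\|\cY\|_\tF),1]$ and $\varepsilon\in[\omega_0/K,\|\cY\|_\tF]$. Solve \eqref{eq:sdp} on $\cL^+$ and set $\cL=\{\zeta:W_\zeta\ne0\}$.
\item Factor the last solution as $W_\zeta=\sum_{j:\zeta_j=\zeta}u_ju_j^\top$. Let $G$ be the matrix whose $j$th row is the vectorized rank-one matrix $(Y(\zeta_j)^\top u_j)\circ\zeta_j$.
\item Select at most $r'$ rows of $G$ by Lemma \ref{lm:gs}. Return the tensor $\hat\cX$ obtained by projecting each row of $\cM_1(\cY)$ onto their span.
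\end{enumerate}
\end{algorithm}

\section{Statistical Theory}\label{sec:theory}

Except in Corollary \ref{co:grid}, the data are deterministic, and probabilities refer to the algorithm alone. The success probability $0.99$ is reached with $\beta$ inverse polynomial in the parameters. It can be raised further at a cost polynomial in $\log(1/\beta)$.

\subsection{Assumptions}

Our first assumption concerns a single term and leaves the rest of the tensor unstructured.

\begin{Assumption}[Isolated component]\label{as:component}
$\cY=\lambda\,a\circ b\circ\xi+\cZ$ with unit $a,b,\xi$. For some $\kappa\ge1$, $\delta\in(0,1]$ and $\varepsilon>0$:
\begin{itemize}
\item[(a)] there are unit vectors $x,y$ with $\langle a,x\rangle\wedge\langle b,y\rangle\ge1/\kappa$ and $\|\cZ\times_1x\|_\tF\vee\|\cZ\times_2y\|_\tF\le\varepsilon$;
\item[(b)] $\delta\|\cZ\times_ju\|_\tF\le\|\cZ^\xi\times_ju\|_\tF+\varepsilon\|u\|$ for $j=1,2$ and all $u\in\bbR^{p_j}$.
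\end{itemize}
\end{Assumption}

Part (a) bounds $\cZ$ on just two slices, whose positions are unknown. Part (b) says that no large slice of $\cZ$ follows $\xi$ to within angle $\delta$. Some such condition is needed to identify $a$ and $b$, because two terms with the same function can be rotated into each other. Neither part limits the rank or the norm of $\cZ$.

\begin{Assumption}[Conditioning]\label{as:cp}
In \eqref{eq:cp}, $\lambda_l\ge0$, and $A=[a_1,\dots,a_r]$ and $B=[b_1,\dots,b_r]$ have full column rank and condition number at most $\kappa$.
\end{Assumption}

Assumption \ref{as:cp} does not restrict the sizes of the singular values or the singular functions. In particular, the $\xi_l$ may be linearly dependent.

\subsection{Global Recovery under an Arbitrary Remainder}

\begin{Theorem}\label{thm:list}
Let $\cY$ be any tensor. Scheme (A) returns at most $(p\log(1/\beta))^{Ck}\rho^{-4}$ functions, in time polynomial in this number, $m$ and $\log(2+\|\cY\|_\tF/\varepsilon)$. For each singular triple $(x,y,\xi)$ with residual at most $\varepsilon$ and value at least $\varepsilon/\rho$, with probability at least $1-k\beta$,
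$$\min_{\zeta\in\cL_k}\dist(\zeta,\xi)\le(2^{11}\rho)^{1-2^{-k}}.$$
\end{Theorem}

\begin{Remark}[A tensor has few singular functions]
Take $k=1$ and $\beta=1/3$. Consider singular functions as in the theorem with pairwise distances above $2(2^{11}\rho)^{1/2}$. Each is hit with probability at least $2/3$, and no element of the list hits two of them. Their number is therefore polynomial in $p$ and $1/\rho$, although a net of the unit sphere of $\cH$ has size exponential in $m$.
\end{Remark}

\begin{Theorem}\label{thm:component}
Fix $\gamma\in(0,1]$. Suppose Assumption \ref{as:component} holds and $\lambda\ge C_0\kappa^7\varepsilon/\delta^{1+\gamma}$. Run scheme (A) with $\rho=2^{-11}(\delta/32)^{1+\gamma}$ and $k=\lceil\log_2(2/\gamma)\rceil$, followed by Algorithm \ref{alg:recover}. The time is polynomial in $p$, $m$, $\kappa$, $1/\delta$ and $\log(2+\|\cY\|_\tF/\varepsilon)$, with degree $O(k)$. With probability at least $0.99$, exactly one output has $\dist(\hat\xi,\xi)\le\delta/2$, and this output satisfies
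\begin{equation}\label{eq:errors}
\begin{gathered}
\dist(\hat a,a)\vee\dist(\hat b,b)\le\frac{C\kappa^4\varepsilon}{\lambda\delta},\qquad
\dist(\hat\xi,\xi)\le\frac{C\kappa^4\varepsilon}{\lambda},\\
\|\hat\lambda\,\hat a\circ\hat b\circ\hat\xi-\lambda\,a\circ b\circ\xi\|_\tF\le\frac{C\kappa^7\varepsilon}{\delta}.
\end{gathered}
\end{equation}
\end{Theorem}

The size of $\cZ$ enters only through a logarithm in the running time. The remainder may have components of its own, so the algorithm may return other terms as well. In the CP model, we can account for all outputs and remove $\gamma$.

\begin{Theorem}[Wedin theorem for CP models]\label{thm:wedin}
Suppose \eqref{eq:cp} and Assumption \ref{as:cp} hold, with $\|\cE\|_\op\le E$ for some $E>0$. Given $\delta_0\in(0,1]$, call $l$ \emph{resolvable} if
$$\dist(\xi_l,\xi_{l'})\ge\delta_0\ \text{ for all } l'\ne l,\qquad\text{and}\qquad\lambda_l\delta_0\ge C_0\kappa^8E .$$
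Run scheme (B) and Algorithm \ref{alg:recover} with $\varepsilon=2E$ and $\delta=\delta_0/\kappa$. The time is a fixed polynomial in $p$, $m$, $\kappa$, $1/\delta_0$ and $\log(2+\|\cY\|_\tF/E)$. With probability at least $0.99$, every resolvable $l$ has an output with
\begin{gather*}
\dist(\hat a_l,a_l)\vee\dist(\hat b_l,b_l)\le\frac{C\kappa^5E}{\lambda_l\delta_0},\qquad\dist(\hat\xi_l,\xi_l)\le\frac{C\kappa^4E}{\lambda_l},\\
\|\hat\lambda_l\,\hat a_l\circ\hat b_l\circ\hat\xi_l-\lambda_l\,a_l\circ b_l\circ\xi_l\|_\tF\le\frac{C\kappa^8E}{\delta_0}.
\end{gather*}
On this event, if all $l$ are resolvable, there are exactly $r$ outputs.
\end{Theorem}

\begin{Remark}[Interpretation of the error bound]
The product $\lambda_l\delta_0$ plays the role of the spectral gap. As for matrices, the other components may be much stronger, weaker than the noise, or indistinguishable from each other. For bounded $\kappa$, Proposition \ref{prop:lower} shows that the two rates and the signal condition are optimal up to constants.
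\end{Remark}

\begin{Corollary}[Discretely observed curves]\label{co:grid}
Suppose Assumption \ref{as:cp} holds and \eqref{eq:cp} is observed at any $n$ time points, with independent $N(0,\sigma^2)$ errors. Give $\bbR^n$ the empirical $L^2$ norm, and project all curves onto a fixed $m$-dimensional subspace by the orthogonal projection $\Pi$. With probability at least $1-2e^{-p}$, Theorem \ref{thm:wedin} applies to the components $\lambda_l\,a_l\circ b_l\circ\Pi\xi_l$, after normalizing $\Pi\xi_l$, with
$$E=\sup_t\|\cE_{\cdot\cdot t}\|+4\sigma\sqrt{pm/n}.$$
\end{Corollary}

In the setting of \citet{hsz}, this removes the warm start, the near-orthogonality and its bias term, and all factors of $r$ and $\lambda_{\max}/\lambda_{\min}$. The corollary treats the Gaussian errors as adversarial, so its dependence on $m$ is not sharp.

\subsection{Low-rank Approximation}

\begin{Theorem}[Eckart--Young theorem for CP models]\label{thm:ey}
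Let $\cY$ be any tensor, $r\le p_1\wedge p_2$ and $r'\ge r$. Let $\Delta$ be the minimum of $\|\cY-\cX\|_\tF$ over all $\cX$ that satisfy Assumption \ref{as:cp}. Algorithm \ref{alg:ey} runs in time polynomial in $p$, $m$, $\kappa$ and $\log(2+\|\cY\|_\tF/\omega)$. It returns a sum $\hat\cX$ of at most $r'$ rank-one terms such that, with probability at least $0.99$,
$$\|\cY-\hat\cX\|_\tF\le C\kappa^8\sqrt{\frac{r'+1}{r'+1-r}}\,(\Delta+\omega).$$
\end{Theorem}

The square root is at most $\sqrt{1+1/\gamma}$ for $r'=\lceil(1+\gamma)r\rceil$, and equals $\sqrt{r+1}$ for $r'=r$.

\begin{Corollary}[Several functional modes]\label{co:modes}
Let $\cH=\cH_1\otimes\dots\otimes\cH_q$ be finite-dimensional, and restrict $\xi$ and the $\xi_l$ to be products of $q$ functions. Then the error bounds of Theorems \ref{thm:component}--\ref{thm:ey} can be attained by outputs of the same product form, with $C$ replaced by $C\sqrt q$.
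\end{Corollary}

\section{Discussion}

Our results are theoretical. We have not optimized the constants, the powers of $\kappa$ or the number of walks, and we report no experiments. Whether a few walks suffice on typical data is an empirical question.

Two losses remain. For arbitrary remainders, the choice $\gamma=1/\log_2(2/\delta)$ in Theorem \ref{thm:component} gives the signal condition $\lambda\delta\gtrsim\kappa^7\varepsilon$, but the degree of the running time is then of order $\log\log(4/\delta)$. We do not know whether a fixed polynomial suffices, as it does for CP models. We also do not know whether the constant factor in Theorem \ref{thm:ey} is attainable with exactly $r$ terms.

Finally, it would be useful to extend Theorem \ref{thm:list} to direct summands larger than $1\times1$. This would give dimension-free guarantees for block term decompositions.

\appendix
\newpage
\begin{center}{\bf\Large Supplement to ``Functional Tensor Singular Value Decomposition with Arbitrary Rank and Arbitrary Remainder''}\end{center}

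\section{Proofs}

\subsection{Proof of Proposition \ref{prop:lower}}

Choose $\xi_1,\xi_2$ at distance $\delta_0$ with $\langle\xi_1,\xi_2\rangle\ge0$, so that $\|\xi_1-\xi_2\|\le\sqrt2\delta_0$. Let $e_1^\theta,e_2^\theta$ be the standard basis of $\bbR^2$ rotated by $\theta$, and put
$$\cX_\theta=\lambda\sum_{l=1}^2e_l^\theta\circ e_l^\theta\circ\xi_l=\lambda I\circ\xi_2+\lambda\,e_1^\theta\circ e_1^\theta\circ(\xi_1-\xi_2).$$
Then $\|\cX_\theta-\cX_0\|_\op\le\|\cX_\theta-\cX_0\|_\tF\le2\lambda\delta_0\sin\theta$. Take $\sin\theta=E/(2\lambda\delta_0)$. For the last claim, compare $\lambda\,a\circ b\circ\xi$ with $\lambda\,a\circ b\circ\xi'$, where $\|\xi-\xi'\|=E/\lambda\le1$. \qed

\subsection{Proof of Theorem \ref{thm:list}}

The following three lemmas analyze Algorithm \ref{alg:zoom}. They are proved in Section \ref{sec:lemmas}.

\begin{Lemma}[Scaling]\label{lm:scale}
Let $0<\alpha\le2^{-10}$. Step 2 of Algorithm \ref{alg:zoom} stops within $1+2p\alpha^{-1}\log(1+\|\cY'\|_\tF^2/\tau^2)$ iterations, and $\sum_kM_k^2\preceq I$. If $(x,y,\xi)$ is a singular triple of $\cY'$ with residual at most $\tau$ and value at least $\tau/\alpha$, then $\lambda_{\max}(M(\xi))\ge1-3\alpha$.
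\end{Lemma}

\begin{Lemma}[Localization]\label{lm:walk}
Let $M_1,\dots,M_m$ be symmetric $p\times p$ matrices with $\sum_kM_k^2\preceq I$, and let $0<\alpha\le2^{-10}$. Suppose a unit vector $\xi$ has $\lambda_{\max}(M(\xi))\ge1-3\alpha$. Then one walk of Step 3 satisfies $\min_{t<N}\|c(z_t)-\xi\|\le8\sqrt\alpha$ with probability at least $1/(30p^4)$.
\end{Lemma}

\begin{Lemma}[One-step contraction]\label{lm:zoom}
Let $0<\alpha\le2^{-10}$ and $0<\eta\le1$. Let $(x,y,\xi)$ be a singular triple of $\cY$ with residual at most $\varepsilon$ and value $\mu\ge2\varepsilon/(\alpha\eta)$, and suppose $\dist(\zeta,\xi)\le\eta$. With probability at least $1-\beta$, some output of $\Zoom(\zeta,\eta,\varepsilon,\alpha)$ is within distance $32\sqrt\alpha\,\eta$ of $\xi$.
\end{Lemma}

Since $\|\cY'\|_\tF/\tau\le\|\cY\|_\tF/\varepsilon$, one call takes time polynomial in $p$, $m$, $1/\alpha$, $\log(1/\beta)$ and $\log(2+\|\cY\|_\tF/\varepsilon)$.

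\begin{proof}[Proof of Theorem \ref{thm:list}]
Put $\alpha_j=2\rho/\eta_j=2^{-10}(2^{11}\rho)^{2^{-j}}\le2^{-10}$. Then
$$\frac{2\varepsilon}{\alpha_j\eta_j}=\frac{\varepsilon}{\rho},\qquad 32\sqrt{\alpha_j}\,\eta_j=(2^{11}\rho\,\eta_j)^{1/2}=\eta_{j+1}.$$
Since $\eta_0=1$, Lemma \ref{lm:zoom} and induction give $\dist(\xi,\cL_j)\le\eta_j$ with probability at least $1-j\beta$. Round $j$ multiplies the length of the list by at most $Cp^5\log(1/\beta)\alpha_j^{-2}$, and $\prod_{j<k}\alpha_j^{-2}\le2^{20k}\rho^{-4}$. This bounds the length and the time.
\end{proof}

\subsection{Proofs of Lemmas in Theorem \ref{thm:list}}\label{sec:lemmas}

\begin{proof}[Proof of Lemma \ref{lm:scale}]
We drop the primes. The map $P_t\mapsto P_{t+1}$ is a composition of two order-reversing maps, and $P_1\succeq P_0$. Hence $P_t$ increases. Also $Q_t\succeq\tau I$, so $P_t\preceq(\tau+\|\cY\|_\tF^2/\tau)I$. Each iteration that does not stop multiplies $\det P_t$ by at least $1+\alpha$. This bounds the number of iterations.

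At termination $P^{-1}\preceq P_t^{-1}\preceq(1+\alpha)P^{-1}$. With $\Psi=\sum_kY_k^\top P^{-1}Y_k$, we therefore have
\begin{equation}\label{eq:fixed}
P=\tau I+\sum_kY_kQ^{-1}Y_k^\top,\qquad\tau I+\Psi\preceq Q\preceq\tau I+(1+\alpha)\Psi .
\end{equation}
Thus $\sum_kK_kK_k^\top\preceq I$ and $\sum_kK_k^\top K_k\preceq I$, which means $\sum_kM_k^2\preceq I$. By the Cauchy--Schwarz inequality, $\|K(\xi)\|\le1$. Consequently
$$\tau/\alpha\le x^\top Y(\xi)y=(P^{1/2}x)^\top K(\xi)(Q^{1/2}y)\le(x^\top Px\cdot y^\top Qy)^{1/2}.$$
So at least one of $x^\top Px$ and $y^\top Qy$ is at least $\tau/\alpha$.

Suppose $w=y^\top Qy\ge\tau/\alpha$. The sum $y^\top\Psi y=\sum_k\|P^{-1/2}Y_ky\|^2$ does not depend on the orthonormal basis of $\cH$. Take a basis that contains $\xi$, and use $P\succeq\tau I$ on the other basis vectors. This gives
$$y^\top\Psi y\le\|P^{-1/2}Y(\xi)y\|^2+\tau^{-1}\|\cY^\xi\times_2y\|_\tF^2\le\|K(\xi)\|^2w+\tau .$$
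By \eqref{eq:fixed}, $w\le\tau+(1+\alpha)(\|K(\xi)\|^2w+\tau)$. Hence $\|K(\xi)\|^2\ge(1+\alpha)^{-1}-2\tau/w\ge1-3\alpha$. If instead $x^\top Px\ge\tau/\alpha$, the same computation with the first equation in \eqref{eq:fixed} gives the same bound. Finally, $\lambda_{\max}(M(\xi))=\|K(\xi)\|\ge\|K(\xi)\|^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:walk}]
We compare the walk with a planted walk whose drift is $\xi$.

\emph{The potential.} Let $F(z)=\log\tr\,e^{M(z)}$ and $R_z=e^{M(z)}/\tr\,e^{M(z)}$. The function $F$ is convex with gradient $c(z)$. Since $\|M(h)\|\le\|h\|$, we have $\|c(z)\|\le1$. The Golden--Thompson inequality $\tr\,e^{U+V}\le\tr(e^Ue^V)$ and Hoeffding's lemma give
\begin{equation}\label{eq:gt}
F(z+h)-F(z)\le\log\tr\big(R_ze^{M(h)}\big)\le\langle c(z),h\rangle+\|h\|^2/2 .
\end{equation}
Together with convexity, this shows that $c$ is 1-Lipschitz.

\emph{One planted step.} Fix $z$. Put $c=c(z)$, $z'=z+\alpha\xi$, $c'=c(z')$ and $V_k=M_k-c_k'I$. Then
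$$\sum_kV_k^2\preceq4I,\qquad \tr\Big(R_{z'}\sum_kV_k^2\Big)\le1-\|c'\|^2\le1-\|c\|^2+2\alpha .$$
Let $g$ be standard Gaussian. Apply the first inequality in \eqref{eq:gt}, then $\bbE\langle c',g\rangle=0$ and $\log t\le t-1$, and then Lemma \ref{lm:moment}:
\begin{align*}
\bbE F(z'+\sqrt\alpha\,g)-F(z')&\le\tr\big(R_{z'}\,\bbE e^{\sqrt\alpha V(g)}\big)-1\\
&\le\frac\alpha2(1-\|c\|^2+2\alpha)+\sum_{j\ge2}\frac{(2\alpha)^j}{j!}\le\frac\alpha2(1-\|c\|^2)+4\alpha^2 .
\end{align*}
By \eqref{eq:gt}, $F(z')-F(z)\le\alpha\langle c,\xi\rangle+\alpha^2/2$. Adding the two bounds yields
\begin{equation}\label{eq:step}
\bbE F(z+\alpha\xi+\sqrt\alpha\,g)-F(z)\le\alpha-\frac\alpha2\|\xi-c\|^2+5\alpha^2 .
\end{equation}

\emph{Change of measure.} Let $\mathbb P_*$ be the law of the walk $z_{t+1}=z_t+\alpha\xi+\sqrt\alpha\,g_t$ with $z_0=0$, and put $T=N\alpha$. Its Kullback--Leibler divergence from the law $\mathbb P$ of the algorithm's walk is
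$$J={\rm KL}(\mathbb P_*\,\|\,\mathbb P)=\frac\alpha2\sum_{t<N}\bbE_*\|\xi-c(z_t)\|^2 .$$
If $v$ is a leading unit eigenvector of $M(\xi)$, then $\bbE_*F(z_N)\ge\bbE_*v^\top M(z_N)v\ge T(1-3\alpha)$. Also $F(0)=\log p$. Summing \eqref{eq:step} over $t$ therefore gives
$$J\le\log p+8\alpha T .$$
By the choice of $N$, $\log p\le8\alpha T\le\log p+1$. Hence $J\le16\alpha T$ and $J\le2\log p+1$.

The first bound says that the average over $t$ of $\bbE_*\|\xi-c(z_t)\|^2$ is at most $32\alpha$. By Markov's inequality, the event $\Omega$ in the lemma has $\mathbb P_*(\Omega)\ge1/2$. The data processing inequality gives $J\ge\frac12\log(1/\mathbb P(\Omega))-\log2$. By the second bound, $\mathbb P(\Omega)\ge e^{-2J}/4\ge1/(4e^2p^4)\ge1/(30p^4)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:zoom}]
We have $1\le\|L\xi\|\le\sqrt2$ and $\|L\|\le1/\eta$. Put $\xi'=L\xi/\|L\xi\|$. Then
$$\cY'=\|L\xi\|\,Y(\xi)\circ\xi'+\cY^\xi\times_3L .$$
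Hence $(x,y,\xi')$ is a singular triple of $\cY'$ with residual at most $\varepsilon/\eta=\tau$ and value at least $\mu-\tau\ge\tau/\alpha$. By Lemmas \ref{lm:scale} and \ref{lm:walk}, with probability at least $1-\beta$ some walk visits a point with $c(z_t)=\xi'+e$, where $\|e\|\le8\sqrt\alpha\le1/4$.

Write $e=e_0\zeta+e_\perp$ with $e_\perp\perp\zeta$. The corresponding output is parallel to
$$\xi+\|L\xi\|\,(e_0\zeta+\eta\,e_\perp).$$
This vector has norm at least $1-\sqrt2/4\ge1/2$. Since $\dist(\zeta,\xi)\le\eta$, its component orthogonal to $\xi$ has norm at most $\sqrt2\,\eta\,(|e_0|+\|e_\perp\|)\le2\eta\|e\|$. Its distance from $\xi$ is thus at most $4\eta\|e\|\le32\sqrt\alpha\,\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:component}}

We first show that, near $\xi$, the score acts as an inverse distance.

\begin{Lemma}\label{lm:score}
Suppose Assumption \ref{as:component} holds, $\lambda\ge4\kappa\varepsilon$ and $d=\dist(\zeta,\xi)\le\delta/2$.
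\begin{itemize}
\item[(a)] $S(\zeta)\ge(2d+4\kappa\varepsilon/\lambda)^{-1}$.
\item[(b)] If $S(\zeta)\ge s\ge16\kappa/\delta$, then $d\le4\kappa/s$. Moreover, a maximizer $u$ in \eqref{eq:score} with $\|Y(\zeta)^\top u\|=1$ satisfies $\|u\|\le1/(\varepsilon s)$ and $\|\cZ\times_1u\|_\tF\le8\kappa/(\delta s)$. The same holds in mode 2.
\end{itemize}
\end{Lemma}

\begin{proof}
By symmetry, it suffices to treat mode 1.

(a) Take $u=x$ and put $w=\lambda\langle a,x\rangle\ge\lambda/\kappa\ge4\varepsilon$. The numerator in \eqref{eq:score} is at least $w\sqrt{1-d^2}-\varepsilon\ge w/2$. The denominator is at most $wd+2\varepsilon$.

(b) We have $\|\cY^\zeta\times_1u\|_\tF\le1/s$ and $\varepsilon\|u\|\le1/s$. Contract $\cY^\zeta\times_1u$ with $y$. By Assumption \ref{as:component}(a), the contribution of $\cZ$ has norm at most $\varepsilon\|u\|$. Therefore
\begin{equation}\label{eq:contract}
\lambda\,|\langle a,u\rangle|\,d\le2\kappa/s .
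\end{equation}
It follows that $\|\cZ^\zeta\times_1u\|_\tF\le3\kappa/s$. By Assumption \ref{as:component}(b),
$$\delta\|\cZ\times_1u\|_\tF\le\|\cZ^\zeta\times_1u\|_\tF+d\,\|\cZ\times_1u\|_\tF+1/s .$$
Hence $\|\cZ\times_1u\|_\tF\le8\kappa/(\delta s)\le1/2$. Since $\|Y(\zeta)^\top u\|=1$, we get $\lambda|\langle a,u\rangle|\ge1/2$. Now \eqref{eq:contract} gives $d\le4\kappa/s$.
\end{proof}

\begin{Lemma}\label{lm:recover}
Suppose Assumption \ref{as:component} holds, $\lambda\delta\ge C\kappa^7\varepsilon$ for a sufficiently large $C$, and $\dist(\xi,\cL)\le\delta/32$. With probability at least $1-\beta(2+\log_2(2+\|\cY\|_\tF/\varepsilon))$, exactly one output of Algorithm \ref{alg:recover} has $\dist(\hat\xi,\xi)\le\delta/2$, and it satisfies \eqref{eq:errors}.
\end{Lemma}

\begin{proof}
The triple $(x,y,\xi)$ has residual at most $\varepsilon$ and value at least $\lambda/\kappa^2-\varepsilon\ge\lambda/(2\kappa^2)$. In particular $\lambda\le2\kappa^2\|\cY\|_\tF$. Put $\eta_*=2^{24}\kappa^4\varepsilon/\lambda\le\delta/32$. Lemmas \ref{lm:zoom} and \ref{lm:score}(a) give the following fact.

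\begin{quote}
$(\ast)$ Suppose $\eta_*\le\eta\le1$ and $\dist(\zeta,\xi)\le\eta$. With probability at least $1-\beta$, some output of $\Zoom(\zeta,\eta,\varepsilon,\alpha_*)$ is within $\eta/(64\kappa)$ of $\xi$ and has score at least $16\kappa/\eta$.
\end{quote}
Here we used that the proof of Lemma \ref{lm:score}(a) needs only $d\le1/2$.

\emph{Step 1.} Follow the element of $\cL$ closest to $\xi$. Suppose it is within $\eta_j\ge\eta_*$ of $\xi$ before round $j$. By $(\ast)$, the vector selected in that round has score at least $16\kappa/\eta_j$. It lies within $3\eta_j\le\delta/2$ of $\xi$, hence within $\eta_j/4\le\eta_{j+1}$ by Lemma \ref{lm:score}(b).

Let $j_*$ be the last index with $\eta_j\ge\eta_*$. The loop reaches it because $\eta_*>\varepsilon/\|\cY\|_\tF$. After round $j_*$, the score is at least
$$s:=8\kappa/\eta_*=2^{-21}\lambda/(\kappa^3\varepsilon).$$
Later rounds do not lower the score, and they move the vector by at most $2\eta_{j_*}$ in total. So the final vector is within $\delta/2$ of $\xi$ and has score at least $s\ge64\kappa/\delta$.

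\emph{Step 2.} By Lemma \ref{lm:score}(b), a vector within $\delta/2$ of $\xi$ that passes the threshold is within $\delta/16$ of $\xi$. The first such vector in the ordering is therefore kept, and all later ones are dropped. The kept vector $\zeta$ has score at least $s$, so $\dist(\zeta,\xi)\le4\kappa/s\le C\kappa^4\varepsilon/\lambda$.

\emph{Step 3.} The returned tensor does not change when $u$, $v$ or $\zeta$ changes sign. We may thus assume that $\langle a,u\rangle$, $\langle b,v\rangle$ and $\langle\xi,\zeta\rangle$ are nonnegative. Put
$$\theta=8\kappa/(\delta s)\le C\kappa^4\varepsilon/(\lambda\delta),\qquad t=\lambda\langle a,u\rangle\langle\xi,\zeta\rangle,\qquad t'=\lambda\langle b,v\rangle\langle\xi,\zeta\rangle .$$
By Lemma \ref{lm:score}(b), $\|\hat b-tb\|\le\theta$ and $\|\hat a-t'a\|\le\theta$. Hence $t$ and $t'$ are within $\theta$ of $1$, and $\|\hat a-a\|\vee\|\hat b-b\|\vee\|\zeta-\xi\|\le2\theta$. Moreover,
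$$\lambda\,u^\top Y(\zeta)v=\frac{tt'}{\langle\xi,\zeta\rangle}+\lambda\,u^\top Z(\zeta)v,\qquad|\lambda\,u^\top Z(\zeta)v|\le\frac{\lambda\theta}{\varepsilon s}\le C\kappa^3\theta .$$
The hypothesis makes $\kappa^3\theta$ small. So $u^\top Y(\zeta)v\neq0$ and $|\hat\lambda/\lambda-1|\le C\kappa^3\theta$. The Frobenius error is at most $C\lambda\kappa^3\theta\le C\kappa^7\varepsilon/\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:component}]
The triple $(x,y,\xi)$ has residual at most $\varepsilon$ and value at least $\lambda/(2\kappa^2)\ge\varepsilon/\rho$. Since $(1+\gamma)(1-2^{-k})\ge1$, Theorem \ref{thm:list} gives $\dist(\xi,\cL_k)\le\delta/32$ with probability at least $1-k\beta$. Apply Lemma \ref{lm:recover}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:wedin}}

Since $A$ has unit columns, $1/\kappa\le\sigma_{\min}(A)\le1\le\|A\|\le\kappa$, and likewise for $B$. Let $x_1,\dots,x_r$ be the columns of $A(A^\top A)^{-1}$, so that
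\begin{equation}\label{eq:dual}
\langle x_l,a_{l'}\rangle=1_{\{l=l'\}},\qquad1\le\|x_l\|\le\kappa,\qquad\sum_lx_lx_l^\top=(AA^\top)^\dagger\preceq\kappa^2I .
\end{equation}
Define $y_l$ from $B$ in the same way, and let $\bar x_l,\bar y_l$ be the normalized vectors.

Let $\mathcal W$ be the sum of $\cE$ and the terms of $\cX$ indexed by a set $\mathcal I$. Suppose $\dist(\zeta,\xi_l)\ge t$ for all $l\in\mathcal I$, where $0<t\le1$. With $\nu^2=\sum_{l\in\mathcal I}\lambda_l^2\langle a_l,u\rangle^2$, we have
$$\|\mathcal W\times_1u\|_\tF\le\|B\|\nu+E\|u\|,\qquad\|\mathcal W^\zeta\times_1u\|_\tF\ge\sigma_{\min}(B)\,t\nu-E\|u\| .$$
The same holds in mode 2. Recalling that $\varepsilon=2E$, we obtain
\begin{equation}\label{eq:sep}
(t/\kappa)\,\|\mathcal W\times_ju\|_\tF\le\|\mathcal W^\zeta\times_ju\|_\tF+\varepsilon\|u\|,\qquad j=1,2 .
\end{equation}
We use \eqref{eq:sep} twice. First let $l$ be resolvable, and take $\mathcal I=[r]\setminus\{l\}$, $\zeta=\xi_l$ and $t=\delta_0$. This shows that the $l$th term satisfies Assumption \ref{as:component} with $\bar x_l$, $\bar y_l$ and $\delta=\delta_0/\kappa$. Second, take $\mathcal I=[r]$, so that $\mathcal W=\cY$. This gives, for every $\zeta$,
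\begin{equation}\label{eq:sound}
S(\zeta)\cdot\min_l\dist(\zeta,\xi_l)\le\sqrt2\,\kappa .
\end{equation}

Consider round $j$ of scheme (B). By \eqref{eq:sound}, every collected vector is within $\eta_j/8$ of some $\xi_l$. Hence $|\cL_{j+1}|\le r$, and the time is polynomial. Suppose $l$ is resolvable and $\dist(\xi_l,\cL_j)\le\eta_j$. By $(\ast)$, some collected vector is within $\eta_j/64$ of $\xi_l$ with probability at least $1-\beta$. By maximality, $\dist(\xi_l,\cL_{j+1})\le\eta_j/64+\eta_j/4\le\eta_{j+1}$. The last list is therefore within $\delta/32$ of $\xi_l$. Lemma \ref{lm:recover} and a union bound over $l$ give the error bounds.

Finally, by \eqref{eq:sound}, every vector kept by Algorithm \ref{alg:recover} is within $\delta/16$ of some $\xi_l$. If all $l$ are resolvable, these $r$ balls are disjoint and each contains exactly one output. \qed

\subsection{Proof of Theorem \ref{thm:ey}}

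Under Assumption \ref{as:cp}, $(\sum_l\lambda_l^2)^{1/2}\le\kappa\|\cX\|_\tF$, so a minimizer $\cX$ exists by compactness. Fix one and put $\cE=\cY-\cX$. Since $\Delta\le\|\cY\|_\tF$, we have $(\sum_l\lambda_l^2)^{1/2}\le2\kappa\|\cY\|_\tF$. We measure the quality of a list by
$$H(\cL)=\Big(\sum_l\lambda_l^2\,\dist(\xi_l,\cL)^2\Big)^{1/2}.$$
The next lemma shows that pruning by \eqref{eq:sdp} loses only a constant factor.

\begin{Lemma}\label{lm:sdp}
For any list $\cL^+$, we have $D(\cL^+)\le\kappa(H(\cL^+)+\Delta)$. The support $\cL'$ of an optimal solution satisfies $H(\cL')\le\kappa^2(H(\cL^+)+2\Delta)$.
\end{Lemma}

\begin{proof}
For feasible $(W_\zeta)$, the square root of the objective in \eqref{eq:sdp} is a seminorm $|\cY|_W$ of the tensor. It satisfies $|\cE|_W\le\kappa\Delta$, because $\sum_\zeta W_\zeta\preceq\kappa^2I$.

Assign $\|A\|^2x_lx_l^\top$ to the element of $\cL^+$ closest to $\xi_l$. Assign the projection onto the kernel of $A^\top$ to any one element. By \eqref{eq:dual}, this choice is feasible and has $|\cX|_W=\|A\|H(\cL^+)$. The first claim follows.

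For an optimal solution, we have
$$|\cX|_W^2\ge\sigma_{\min}(B)^2\sum_{\zeta\in\cL'}\sum_l\lambda_l^2\,(a_l^\top W_\zeta a_l)\,\dist(\xi_l,\zeta)^2\ge\kappa^{-2}H(\cL')^2,$$
because $\sum_\zeta W_\zeta\succeq I$. Since $|\cX|_W\le D(\cL^+)+\kappa\Delta$, the second claim follows from the first.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ey}]
\emph{Enlarging the list.} Put $\varepsilon_l=\|\cE\times_1\bar x_l\|_\tF\vee\|\cE\times_2\bar y_l\|_\tF$. By \eqref{eq:dual}, $\sum_l\varepsilon_l^2\le2\kappa^2\Delta^2$. The triple $(\bar x_l,\bar y_l,\xi_l)$ has residual at most $\varepsilon_l$, and $\bar x_l^\top Y(\xi_l)\bar y_l\ge\lambda_l/\kappa^2-\varepsilon_l$.

Consider one repetition of Step 1, and put $d_l=\dist(\xi_l,\cL)$. Suppose $\lambda_ld_l\ge K\varepsilon_l+\omega_0$. Take the powers of two $\eta\in[d_l,2d_l)$ and $\varepsilon\in(\eta\lambda_l/K,\,2\eta\lambda_l/K]$. Both lie in the ranges searched by the algorithm. Moreover, $\varepsilon_l\le\varepsilon$ and
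$$\frac{2\varepsilon}{\alpha\eta}\le\frac{\lambda_l}{2\kappa^2}\le\frac{\lambda_l}{\kappa^2}-\varepsilon_l .$$
By Lemma \ref{lm:zoom}, $\dist(\xi_l,\cL^+)\le64\sqrt\alpha\,d_l=d_l/(2\kappa^2)$ with probability at least $1-\beta$. For all other $l$, we use $\cL\subset\cL^+$. Hence, with probability at least $1-r\beta$,
\begin{equation}\label{eq:enlarge}
H(\cL^+)\le\frac{H(\cL)}{2\kappa^2}+\sqrt2K\kappa\Delta+\omega\le\frac{H(\cL)}{2\kappa^2}+C\kappa^7(\Delta+\omega).
\end{equation}

\emph{Iteration.} By \eqref{eq:enlarge} and Lemma \ref{lm:sdp}, each repetition replaces $H(\cL)$ by at most $H(\cL)/2+C\kappa^9(\Delta+\omega)$. Initially $H(\cL)\le2\kappa\|\cY\|_\tF$. Before the last repetition, we therefore have $H(\cL)\le C\kappa^9(\Delta+\omega)$. Applying \eqref{eq:enlarge} and Lemma \ref{lm:sdp} once more, we see that the last program has
$$D:=D(\cL^+)\le C\kappa^8(\Delta+\omega).$$
Throughout, $|\cL|\le p_1^2+1$, so the time is polynomial.

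\emph{Rounding.} Let $U$ have columns $u_j$, and put $W=UU^\top$, so that $I\preceq W\preceq\kappa^2I$. By the definition of $G$, we have $\|U^\top\cM_1(\cY)-G\|_\tF=D$. Hence $G$ is within $D+\kappa\Delta$ of $U^\top\cM_1(\cX)$, which has rank at most $r$. By Lemma \ref{lm:gs}, the projection $\hat G$ of $G$ onto the span of the selected rows satisfies
$$\|G-\hat G\|_\tF\le\sqrt{\frac{r'+1}{r'+1-r}}\,(D+\kappa\Delta).$$
The rows of $W^{-1}U\hat G$ lie in that span, and $\|W^{-1}U\|\le1$. Therefore
$$\|\cY-\hat\cX\|_\tF\le\big\|W^{-1}U\big(U^\top\cM_1(\cY)-\hat G\big)\big\|_\tF\le D+\|G-\hat G\|_\tF,$$
which is the stated bound. Each selected row is a vectorized matrix of rank at most one, so $\hat\cX$ is a sum of at most $r'$ rank-one tensors.
\end{proof}

\subsection{Additional Proofs}

\begin{proof}[Proof of Corollary \ref{co:grid}]
Restricting $\cE$ to the grid and projecting gives a tensor with $\|\cdot\|_\op$ at most $\sup_t\|\cE_{\cdot\cdot t}\|$. In an orthonormal basis of the subspace, the errors become a $p_1\times p_2\times m$ array of independent $N(0,\sigma^2/n)$ entries. A standard Gaussian $d_1\times d_2$ matrix has norm at most $\sqrt{d_1}+\sqrt{d_2}+t$ with probability at least $1-e^{-t^2/2}$. Apply this to both matricizations with $t=\sqrt{2p}$.
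\end{proof}

\begin{proof}[Proof of Corollary \ref{co:modes}]
For a unit $\zeta\in\cH$, let $\tilde\zeta$ be the product of leading left singular vectors of its $q$ matricizations. Let $\Pi_1,\dots,\Pi_q$ be the corresponding commuting orthogonal projections. For every unit product function $\xi$,
$$\dist(\zeta,\tilde\zeta)^2=\|\zeta-\Pi_1\cdots\Pi_q\zeta\|^2\le\sum_i\|\zeta-\Pi_i\zeta\|^2\le q\,\dist(\zeta,\xi)^2 .$$
Hence $\dist(\tilde\zeta,\xi)\le(1+\sqrt q)\,\dist(\zeta,\xi)$. In Algorithm \ref{alg:recover}, replace each output function $\zeta$ by $\tilde\zeta$, with the sign chosen so that $\langle\zeta,\tilde\zeta\rangle\ge0$. In Algorithm \ref{alg:ey}, replace the elements of the last list $\cL^+$ before solving \eqref{eq:sdp}.
\end{proof}

\section{Technical Lemmas}

The first lemma is the operator norm form of the pairing bound of \citet{buchholz}.

\begin{Lemma}\label{lm:moment}
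If $V_1,\dots,V_m$ are symmetric with $\sum_kV_k^2\preceq\sigma^2I$ and $g$ is standard Gaussian, then $\|\bbE V(g)^{2j}\|\le(2j-1)!!\,\sigma^{2j}$, and all odd moments vanish.
\end{Lemma}

\begin{proof}
The odd moments vanish by symmetry. By Wick's formula, $\bbE V(g)^{2j}$ is a sum over the $(2j-1)!!$ pairings. The term of a pairing is $\sum V_{k_1}\cdots V_{k_{2j}}$, summed over indices that agree within each pair.

The map $\Gamma v=\sum_kV_kv\otimes e_k$ has norm at most $\sigma$. Read the product from right to left. When a pair opens, apply $\Gamma$ and store the index in a new tensor factor. When the pair closes, apply $\Gamma^\top$ to that factor. This writes the term as a product of $2j$ operators, each of norm at most $\sigma$.
\end{proof}

\begin{Lemma}[\citealp{gs}]\label{lm:gs}
Given a matrix $G$ and integers $r'\ge r\ge1$, one can select in deterministic polynomial time at most $r'$ rows of $G$ such that the projection $\hat G$ of $G$ onto their span satisfies
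$$\|G-\hat G\|_\tF^2\le\frac{r'+1}{r'+1-r}\,\min_{{\rm rank}(G')\le r}\|G-G'\|_\tF^2 .$$
\end{Lemma}

\end{document}
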